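\documentclass[reqno]{amsart}

\usepackage{amssymb,amsthm}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\oo}{\mathfrak o}
\newcommand{\e}{\mathfrak e}
\newcommand{\g}{\mathfrak g}
\newcommand{\m}{\mathfrak m}
\newcommand{\s}{\mathfrak s}
\newcommand{\w}{\mathfrak w}
\newcommand{\uu}{\mathfrak u}
\newcommand{\lf}{\mathfrak l}
\newcommand{\OO}{\mathcal O}
\newcommand{\WF}{\mathrm{WF}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\ty}[2]{\mathsf{#1}_{#2}}

\title[Finite length of exceptional theta lifts]{Finite length of exceptional theta lifts\\ over $p$-adic fields}
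\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Pi$ be a minimal representation of an exceptional $p$-adic group, and $(G,G')$ a dual pair of the Deligne--Gross triangle, different from $\ty D4\times\ty D4$ in $\ty E8$.
We prove that the vectors of $\Pi$ fixed by a compact open subgroup of one member form a finitely generated representation of the other.
As a consequence, the big theta lift of every irreducible representation has finite length, and so do all its higher homological versions.
For the split pair $\ty D4\times\ty D4$ in $\ty E8$ we show that finite length fails.
The proof goes through a general criterion of finite generation in terms of the wave front set.
\end{abstract}

\maketitle

\section{Introduction}

The local theta correspondence relates the representations of two commuting subgroups $G$ and $G'$ of a $p$-adic group $E$, by restricting to them a small representation $\Pi$ of $E$.
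If $\pi$ is an irreducible representation of $G$, the maximal $\pi$-isotypic quotient of $\Pi$ has the form $\pi\otimes\Theta(\pi)$, and the representation $\Theta(\pi)$ of $G'$ is called the {\em big theta lift} of $\pi$.
The first question on it, preliminary to any form of Howe duality, is whether it has finite length.
For the Weil representation the answer is positive, by the work of Howe and Kudla (\cite{Ho79,Ku86,MVW}).

The same question arises for the minimal representations of exceptional groups, where the correspondence has been studied since the nineties (see \cite{GRS,MS97}).
Here finite length has been obtained for several pairs.
Gan and Savin proved it in \cite{GS23} for $\ty G2$ paired with $PD^\times$, $\mathrm{PGL}_3$ or $\mathrm{PGSp}_6$, and further pairs in groups of type $\ty E6$ and $\ty E7$ are treated in \cite{BS24,GS22,KS23}.
These works compute Jacquet modules of $\Pi$, one pair at a time, and yield much finer information than ours in the cases they cover.
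As far as we know the general question has remained open, in particular for the pairs in $\ty E8$.

In this article we answer it for the twenty types of dual pairs which form the triangle of Deligne and Gross (\cite{DG02}).
For nineteen of them, including $\ty G2\times\ty F4$, $\ty A2\times\ty E6$ and $\ty A1\times\ty E7$ in $\ty E8$, all big theta lifts have finite length, in both directions (Theorem~\ref{thm:main}).
This holds for every rational form, for covering groups, and in every residue characteristic.
It also holds for the higher lifts, whose classical counterparts are studied in \cite{APS}.
The remaining type is $\ty D4\times\ty D4$ in $\ty E8$, and it is a true exception: for its split form some lift has infinite length (Theorem~\ref{thm:D4}).

The proof has two independent parts.
The first, in \S\ref{s:fromto}, applies to any $\Pi$ of finite length.
We show that if all elements of the wave front set of $\Pi$ orthogonal to the Lie algebra of $G'$ are unstable under $G$, then $\Pi^{K'}$ is a finitely generated representation of $G$ for every compact open subgroup $K'$ of $G'$.
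For minimal representations the converse is also true.
The method consists in lowering the level of a vector by conjugation.
It comes from Howe's finiteness theorem for invariant distributions (\cite{Ho74}) and from his analysis of the lattice model of the Weil representation (see \cite[Chapitre~5]{MVW}).
Geometric criteria of a similar kind are known for restrictions of representations of real groups (\cite{Ko98,AG21}).

The second part, in \S\ref{s:unstable}, verifies the instability condition.
For classical pairs this condition reflects the first fundamental theorem of invariant theory.
For exceptional pairs we deduce it from an inequality between a Casimir eigenvalue and the dual Coxeter number, using minimal vectors in the sense of Kempf and Ness (\cite{KN79}) and the quaternionic structure attached to a long root (see \cite{Sw91}).
In \S\ref{s:exc} we check the inequality, which becomes an equality exactly for $\ty D4\times\ty D4$, and we discuss this last pair.

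\section{Definitions}\label{s:def}

We fix a finite extension $F$ of $\Q_p$, with ring of integers $\oo$ and uniformizer $\varpi$, and a character $\psi$ of $F$ which is trivial on $\oo$ and not on $\varpi^{-1}\oo$.
All representations are smooth and complex, and $\pi^\vee$ is the contragredient of $\pi$.

\subsection{Groups and representations}
By a {\em reductive $p$-adic group} we mean a finite topological central extension $G$, possibly trivial, of $\mathbf G(F)$, where $\mathbf G$ is a connected reductive $F$-group.
Its Lie algebra is denoted by the corresponding gothic letter, and the adjoint action by $X\mapsto gX$.
We use the following standard facts, see \cite{BZ76,Be84}, and also \cite{KSz} for covering groups.
\begin{itemize}
\item[(R1)] A representation has finite length if and only if it is admissible and finitely generated.
\item[(R2)] Subrepresentations of finitely generated representations are finitely generated.
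\item[(R3)] Let $V$ be finitely generated. For every compact open subgroup $K$, the space $V^K$ is a finitely generated module over the Bernstein center. If $K$ is small enough, all irreducible subquotients of $V$ have non-zero $K$-fixed vectors.
\item[(R4)] For fixed $K$, the dimension of $\pi^K$ is bounded as $\pi$ varies among irreducible representations.
\end{itemize}

\subsection{Wave front sets}\label{s:wf}
Let $E$ be a reductive $p$-adic group, and $(-,-)$ a non-degenerate invariant symmetric bilinear form on $\e$.
For an $\oo$-lattice $L\subset\e$ we set
\[
L^*=\{X\in\e \;|\; (X,L)\subseteq\oo\}.
\]

The exponential map of $\mathbf E(F)$ is defined and injective on an invariant neighborhood of $0$.
If the extension $E\to\mathbf E(F)$ has degree $r$, we define $\exp Y\in E$ as the $r$-th power of any lift of $\exp(Y/r)\in\mathbf E(F)$.
This gives the exponential map of $E$ on an invariant neighborhood of $0$, where it satisfies $\exp(gY)=g\exp(Y)g^{-1}$ for all $g\in E$.

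Let $\Pi$ be a representation of $E$ of finite length.
By the local character expansion (\cite{Ho74,HC99}, and \cite{Li12} for covering groups) there exist complex numbers $a_\OO$, indexed by the finitely many nilpotent $E$-orbits $\OO\subset\e$, such that
\begin{equation}\label{eq:lce}
\tr\int_\e f(Y)\,\Pi(\exp Y)\,dY=\sum_\OO a_\OO\,\mu_\OO(\hat f)
\end{equation}
for all $f\in C_c^\infty(\e)$ supported near $0$.
Here $\mu_\OO$ is an invariant positive measure on $\OO$, and $\hat f(X)=\int_\e f(Y)\psi((X,Y))\,dY$.

\begin{definition}
The {\em wave front set} $\WF(\Pi)\subset\e$ is the union of the closures of the orbits $\OO$ with $a_\OO\neq0$.
If $\mathbf E$ is absolutely almost simple, an irreducible infinite dimensional representation $\Pi$ is {\em minimal} if all non-zero elements of $\WF(\Pi)$ are conjugate over $\overline F$ to a long root vector.
\end{definition}

We refer to \cite{GS05} for the existence of minimal representations.
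Recall that each nilpotent orbit is stable under multiplication by non-zero squares.

\subsection{Theta lifts}
A {\em commuting pair} $(G,G')$ in $E$ consists of the inverse images of $\mathbf G(F)$ and $\mathbf G'(F)$, where $\mathbf G$ and $\mathbf G'$ are connected reductive $F$-subgroups of $\mathbf E$, under the assumption that $G$ and $G'$ commute elementwise.

\begin{definition}
Let $\pi$ be a representation of $G$ of finite length. Its {\em theta lifts} with respect to $\Pi$ are the representations of $G'$ given by the smooth homology groups
\[
\Theta_i(\pi)=H_i(G,\Pi\otimes\pi^\vee),\qquad i\geq0.
\]
\end{definition}

The linear dual of $\Theta_i(\pi)$ is $\Ext^i_G(\Pi,\pi)$.
For irreducible $\pi$, the space of coinvariants $\Theta(\pi)=\Theta_0(\pi)$ is the big theta lift.
Lifts from $G'$ to $G$ are defined in the same way.

An element $X\in\e$ is {\em $G$-unstable} if the Zariski closure of its $\mathbf G$-orbit contains $0$.
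Equivalently, all homogeneous $\mathbf G$-invariant polynomials of positive degree vanish on $X$.
In this case, by Kempf's rational form of the Hilbert--Mumford criterion (\cite{Ke78}), there exists a cocharacter $\lambda$ of $\mathbf G$ defined over $F$ such that $\lambda(t)X\to0$ as $t\to0$.

\subsection{Exceptional pairs}\label{s:pairs}
Over an algebraically closed field of characteristic zero, consider the chain of simple Lie algebras of \cite{DG02}
\[
\ty A1\subset\ty A2\subset\ty G2\subset\ty D4\subset\ty F4\subset\ty E6\subset\ty E7\subset\ty E8,
\]
where all inclusions have Dynkin index $1$.
Let $\e$ be one of the last six terms, $\g$ an earlier term, and $\g'$ the centralizer of $\g$ in $\e$, assumed to be non-zero.
Up to exchanging $\g$ and $\g'$ there are twenty such triples.
Six of them have $\g=\ty A1$, with $\g'$ equal resp.\ to $\ty A1$, $3\ty A1$, $\ty C3$, $\ty A5$, $\ty D6$, $\ty E7$.
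The others are listed in Table~\ref{table:pairs}.

\begin{definition}
A commuting pair $(G,G')$ in $E$ is {\em exceptional} if, up to exchanging $G$ and $G'$, the Lie algebras of $E$, $G$, $G'$ form over $\overline F$ one of these triples.
\end{definition}

\section{From the wave front set to finite generation}\label{s:fromto}

In this section $E$ is any reductive $p$-adic group, $\Pi$ is a representation of $E$ of finite length, and $(G,G')$ is any commuting pair.

\subsection{Characters of congruence subgroups}
Fix a lattice $\Lambda\subset\e$ with $[\Lambda,\Lambda]\subseteq p^2\Lambda$.
We take it so small that $\exp$ is defined on $\Lambda$, that the Campbell--Hausdorff formula holds on $\Lambda$, that $\exp$ carries the additive Haar measure of $\Lambda$ to a Haar measure, and that (\ref{eq:lce}) holds for functions supported in $\Lambda$.

\begin{lemma}\label{lemma:types}
Let $L\subseteq\Lambda$ be a lattice with $[L,L]\subseteq p^2L$, and let $X\in\e$ satisfy $(X,[L,L])\subseteq p\oo$.
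Then $\exp L$ is a compact open subgroup of $E$, the formula
\[
\chi_X(\exp Y)=\psi((X,Y))
\]
defines a character of $\exp L$, and the multiplicity of $\chi_X$ in $\Pi$ is
\[
\sum_\OO a_\OO\,\mu_\OO(X+L^*).
\]
In particular, if $\chi_X$ occurs in $\Pi$ then $X+L^*$ meets $\WF(\Pi)$.
\end{lemma}
\begin{proof}
The term of degree $j\geq2$ of the Campbell--Hausdorff series is a combination of Lie monomials with coefficients in $p^{1-j}\mathbb Z_p$ (see \cite[Chapitre~II, \S8]{Bou}).
On $L$ these monomials take values in $p^{2(j-2)}[L,L]$.
Hence $\log(\exp Y\exp Z)$ lies in $Y+Z+p^{-1}[L,L]$ for all $Y,Z\in L$, which gives the first two assertions.

Now apply (\ref{eq:lce}) to the function $f$ equal to $\mathrm{vol}(L)^{-1}\psi(-(X,Y))$ for $Y\in L$ and to $0$ elsewhere.
The operator on the left hand side is the projector on the $\chi_X$-isotypic part of $\Pi$, and $\hat f$ is the characteristic function of $X+L^*$.
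\end{proof}

For $n\geq0$ we set
\[
\Lambda_n=\varpi^n\Lambda,\qquad E_n=\exp\Lambda_n,\qquad K'_n=\exp(\Lambda_n\cap\g'),
\]
so that $\Lambda_n^*=\varpi^{-n}\Lambda^*$.

Let $n\geq2d>0$. The lemma applies to $L=\Lambda_{n-d}$ and to all $X\in\Lambda_n^*$, and $E_n$ is the intersection of the kernels of the resulting characters.
Therefore $E_{n-d}/E_n$ is an abelian group, and counting elements we see that $X\mapsto\chi_X$ identifies its dual with $\Lambda_n^*/\Lambda_{n-d}^*$.
The group $E_d$ preserves $\Lambda$ and acts trivially on $\Lambda/\Lambda_d$.
Hence it normalizes $E_{n-d}$ and fixes each of these characters.

\subsection{Lowering the level}

\begin{theorem}\label{thm:fg}
Suppose that all elements of $\WF(\Pi)\cap\g'^\perp$ are $G$-unstable.
Then there exists $d>0$ such that, for all $m\geq d$, the representation $\Pi^{K'_m}$ of $G$ is generated by its $E_{m+d}$-fixed vectors.
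In particular, $\Pi^{K'}$ is a finitely generated representation of $G$ for every compact open subgroup $K'$ of $G'$.
\end{theorem}
\begin{proof}
We first choose $d$.
The cone $\Xi=F^\times\cdot\WF(\Pi)$ is closed, since $F^\times$ has finitely many square classes, and all elements of $\Xi\cap\g'^\perp$ are $G$-unstable.
So the compact set $\Xi\cap\g'^\perp\cap\Lambda^*$ is covered by the open sets $g^{-1}\varpi\Lambda^*$, for $g\in G$.
Choose a finite subset $\Gamma\subset G$ such that it is contained in
\[
\Omega=\bigcup_{g\in\Gamma}g^{-1}\varpi\Lambda^*.
\]
The set $(\Xi\cap\Lambda^*)\setminus\Omega$ is compact and disjoint from the closed set $\g'^\perp$.
Hence for $d$ large enough we have:
\begin{itemize}
\item[(a)] every element of $\Xi\cap\Lambda^*$ which lies in $\g'^\perp+\varpi^d\Lambda^*$ belongs to $\Omega$;
\item[(b)] $g^{-1}\Lambda_{d-1}\subseteq\Lambda$ for all $g\in\Gamma$.
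\end{itemize}

Fix $m\geq d$, and let $V_n$ be the space of vectors of $\Pi$ fixed by both $K'_m$ and $E_n$.
We claim that
\begin{equation}\label{eq:step}
V_n\subseteq\sum_{g\in\Gamma}\Pi(g^{-1})V_{n-1}\qquad\text{for all }n>m+d.
\end{equation}

Let $v\in V_n$. It is a sum of eigenvectors for $E_{n-d}/E_n$, with distinct characters.
Since $K'_m\subseteq E_d$ fixes these characters, each summand is again $K'_m$-fixed.
So we may assume that $v$ is a non-zero eigenvector for $E_{n-d}$, with character $\chi_X$ where $X\in\Lambda_n^*$.
By Lemma~\ref{lemma:types} we may choose $X$ in $\Xi$.

The character $\chi_X$ is trivial on $K'_{n-d}$, because this group is contained in $K'_m$.
This means that $(X,\Lambda_{n-d}\cap\g')\subseteq\oo$.
As $\Lambda_{n-d}\cap\g'$ is a direct summand of $\Lambda_{n-d}$, we obtain $X\in\g'^\perp+\Lambda_{n-d}^*$.

Property (a) now applies to $\varpi^nX$, and provides $g\in\Gamma$ such that
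\[
X\in g^{-1}\varpi^{1-n}\Lambda^*=(g^{-1}\Lambda_{n-1})^*.
\]
By (b) the lattice $g^{-1}\Lambda_{n-1}$ is contained in $\Lambda_{n-d}$.
Therefore $g^{-1}E_{n-1}g$ is a subgroup of $E_{n-d}$ on which $\chi_X$ is trivial, and $\Pi(g)v$ is fixed by $E_{n-1}$.
It is also fixed by $K'_m$, since $g$ commutes with $G'$. This proves (\ref{eq:step}).

The space $\Pi^{K'_m}$ is the union of all $V_n$, so by induction it is generated by $V_{m+d}$.
The latter is finite dimensional because $\Pi$ is admissible.
Finally, any $K'$ contains $K'_m$ for some $m\geq d$, and averaging over $K'$ is a $G$-equivariant surjection $\Pi^{K'_m}\to\Pi^{K'}$.
\end{proof}

\subsection{Finite length}

\begin{definition}
The pair $(G,G')$ is {\em contracting} for $\Pi$ if all elements of $\WF(\Pi)\cap\g'^\perp$ are $G$-unstable and all elements of $\WF(\Pi)\cap\g^\perp$ are $G'$-unstable.
\end{definition}

The passage from finite generation to homological finiteness in the next proof is standard, compare with \cite{AS20}.

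\begin{theorem}\label{thm:length}
Let $(G,G')$ be contracting for $\Pi$, and let $K\subset G$ and $K'\subset G'$ be compact open subgroups.
Then the following statements hold, together with those obtained exchanging $G$ and $G'$.
\begin{enumerate}
\item\label{thm:length:fg} The representation $\Pi^{K'}$ of $G$ is finitely generated, and $\Pi^{K\times K'}$ is a finitely generated module over the Bernstein center of $G$.
\item\label{thm:length:fl} For all $\pi$ of finite length and all $i\geq0$, the representation $\Theta_i(\pi)$ has finite length.
\item\label{thm:length:bd} The length of $\Theta(\pi)$ is bounded as $\pi$ varies among the irreducible representations of $G$ with $\pi^K\neq0$.
\end{enumerate}
\end{theorem}
\begin{proof}
Part (\ref{thm:length:fg}) follows from Theorem~\ref{thm:fg} and (R3).

By (R2), a finitely generated representation of $G$ has a resolution whose terms are finite sums of projective representations $C_c^\infty(G/K_1)$, with $K_1$ compact and open.
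For any $V$ we have
\[
(C_c^\infty(G/K_1)\otimes V)_G\cong V^{K_1},
\]
and the homology of a tensor product can be computed by resolving either factor.

Let us resolve $\pi^\vee$. Then the $\Theta_i(\pi)$ are the homology groups of a complex whose terms are finite sums of spaces $\Pi^{K_1}$.
These are finitely generated representations of $G'$, hence so is $\Theta_i(\pi)$, by (R2).

On the other hand $\Theta_i(\pi)^{K'}=H_i(G,\Pi^{K'}\otimes\pi^\vee)$, because taking $K'$-fixed vectors is exact.
Resolving $\Pi^{K'}$, we compute this space from a complex whose terms are finite sums of finite dimensional spaces $(\pi^\vee)^{K_1}$.
Since $K'$ is arbitrary, $\Theta_i(\pi)$ is admissible, and part (\ref{thm:length:fl}) follows from (R1).

For part (\ref{thm:length:bd}), use (R3) to choose $K'$ such that all irreducible subquotients of $\Pi^K$ have non-zero $K'$-fixed vectors.
Let $\Pi^{K'}$ be generated by $s$ vectors, all fixed by $K_1\subset G$.
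If $\pi$ is irreducible with $\pi^K\neq0$, then $\pi^\vee$ is a quotient of $C_c^\infty(G/K)$, so $\Theta(\pi)$ is a quotient of $\Pi^K$.
Its length is then at most
\[
\dim\Theta(\pi)^{K'}=\dim\Hom_G(\Pi^{K'},\pi)\leq s\dim\pi^{K_1},
\]
which is bounded by (R4).
\end{proof}

\begin{example}
Let $\Pi$ be the Weil representation of the metaplectic group of $V\otimes V'$, where one of the spaces $V$, $V'$ is quadratic and the other is symplectic.
Let $\mathbf G$ and $\mathbf G'$ be their connected isometry groups.
The elements of $\WF(\Pi)$ are scalar multiples of the squares $w^2\in S^2(V\otimes V')\cong\e$.
Such a square is orthogonal to $\g'$ exactly when the image of $w\colon V'^*\to V$ is totally isotropic, and then a cocharacter of $\mathbf G$ acting on that image with weight $1$ contracts it to $0$.
By symmetry the pair is contracting, and we recover the classical theorem on finite length.
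\end{example}

\subsection{A converse}

\begin{proposition}
Let $\Pi$ be minimal, and suppose that $\Pi^{K'}$ is a finitely generated representation of $G$ for all compact open $K'\subset G'$.
Then all elements of $\WF(\Pi)\cap\g'^\perp$ are $G$-unstable.
\end{proposition}
\begin{proof}
Suppose that $X\in\WF(\Pi)\cap\g'^\perp$ and $P(X)\neq0$, where $P$ is a homogeneous $\mathbf G$-invariant polynomial of positive degree.
Multiplying by a square we may assume $X\in\Lambda^*$.
The non-zero orbits in $\WF(\Pi)$ are open and closed in $\WF(\Pi)\setminus\{0\}$, since they lie in a single geometric orbit.
So the orbit $\OO$ of $X$ has $a_\OO\neq0$, and we can choose $d>0$ such that $\WF(\Pi)\cap(X+\varpi^d\Lambda^*)\subseteq\OO$ and $|P|$ is constant on $X+\varpi^d\Lambda^*$.

For $n\geq d$ set
\[
X_n=\varpi^{-2n}X,\qquad L=(\Lambda_d\cap\g')+\Lambda_{2n-d}.
\]
We have $[L,L]\subseteq p^2(\Lambda_{2d}\cap\g')+p^2\Lambda_{2n}$, so Lemma~\ref{lemma:types} applies to $L$ and $X_n$.
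Moreover $X_n+L^*\subseteq\varpi^{-2n}(X+\varpi^d\Lambda^*)$.
Hence $\chi_{X_n}$ occurs in $\Pi$, with multiplicity $a_\OO\,\mu_\OO(X_n+L^*)\neq0$.
Since it is trivial on $K'_d$, its eigenvectors lie in $\Pi^{K'_d}$.

By assumption $\Pi^{K'_d}$ is generated by $E_m$-fixed vectors, for some $m$.
So there exists $g\in G$ such that the projector on the $\chi_{X_n}$-isotypic part does not kill $\Pi(g)\Pi^{E_m}$.
This forces $\chi_{X_n}$ to be trivial on $\exp(L\cap g\Lambda_m)$, that is, $X_n\in L^*+g\Lambda_m^*$.
Thus $|P|$ takes the value $|P(X_n)|$ on $g\Lambda_m^*$, hence also on the compact set $\Lambda_m^*$.
This is impossible for $n$ large.
\end{proof}

\section{Unstable elements of the minimal orbit}\label{s:unstable}

Here the base field is $\C$.
Let $\mathbf E$ be an almost simple group with Lie algebra $\e$, highest root $\theta$ and dual Coxeter number $h$.
We normalize the invariant form by $(\theta^\vee,\theta^\vee)=2$, and denote by $\OO_{\min}$ the orbit of a root vector $e_\theta$.

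Let $\mathbf G$ and $\mathbf G'$ be commuting connected reductive subgroups, with $\g$ simple.
Choose a maximal compact subgroup of $\mathbf E$ containing maximal compact subgroups of both, and let $\uu$ be its Lie algebra.
On $\uu$ we have the scalar product $\langle x,y\rangle=-(x,y)$, which we extend to a Hermitian product on $\e$.

The subalgebras $\g$ and $\g'$ are orthogonal, because they commute and $\g=[\g,\g]$. We write
\[
\e=\g\oplus\g'\oplus\m
\]
for the orthogonal decomposition, and $q$, $q'$ for the projections on $\g$, $\g'$. They preserve $\uu$.

If $\lf$ is the complexification of a subalgebra of $\uu$, its {\em Casimir operator} on $\e$ is $C_\lf=\sum_j\mathrm{ad}(e_j)\,\mathrm{ad}(e^j)$, where $(e_j)$ and $(e^j)$ are bases of $\lf$ dual with respect to the form $(-,-)$ of $\e$.

\subsection{A quadratic identity}

\begin{lemma}\label{lemma:quadratic}
Suppose that $C_\g$ acts on $\g$ by the scalar $c_0$ and on $\m$ by the scalar $c$. Then for all $X\in\OO_{\min}$
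\[
(c_0+2-c)\,(qX,qX)=c\,(q'X,q'X).
\]
\end{lemma}
\begin{proof}
We have the well known identity $[X,[X,Y]]=-2(X,Y)X$ for all $Y\in\e$, which is immediate for $X=e_\theta$.
Summing over dual bases of $\g$ we obtain
\[
(C_\g X,X)=\sum_j\bigl(e_j,[X,[X,e^j]]\bigr)=-2\,(qX,qX).
\]
On the other hand $C_\g$ vanishes on $\g'$ and $(X,X)=0$, so
\[
(C_\g X,X)=c_0\,(qX,qX)-c\,\bigl((qX,qX)+(q'X,q'X)\bigr).
\]
The lemma follows comparing the two expressions.
\end{proof}

\subsection{Subalgebras orthogonal to a long root}
By a {\em long root subalgebra} of $\uu$ we mean a conjugate, under the compact group, of the copy of $\mathfrak{su}(2)$ attached to $\theta$.

\begin{lemma}\label{lemma:trace}
Let $\s$ be a long root subalgebra of $\uu$, and $\lf_0$ a subalgebra of $\uu$ orthogonal to $\s$, with complexification $\lf$.
Then every unit vector $x\in\s$ satisfies
\[
\langle C_\lf x,x\rangle\leq\frac{h-2}{2}.
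\]
\end{lemma}
\begin{proof}
We have an orthogonal decomposition $\uu=\s\oplus\mathfrak c\oplus\w$, where $\mathfrak c$ is the centralizer of $\s$.
The complexification of $\w$ is the sum of the eigenspaces of the coroot with eigenvalues $\pm1$, and each of them has dimension $2h-4$.
So $\w$ has dimension $4(h-2)$, and it is a sum of copies of the quaternionic representation of $\s$.

Let $x=x_1,x_2,x_3$ be an orthonormal basis of $\s$. With our normalization, the operators $J_i=\sqrt2\,\mathrm{ad}(x_i)|_\w$ are anticommuting orthogonal complex structures, and $J_1J_2=\pm J_3$.

For $y\in\lf_0$ let $\bar y$ be its component in $\w$, and let $A\subseteq\w$ be the space of all such components.
Since $y\in\mathfrak c\oplus\w$, we have $\sqrt2\,[x_i,y]=J_i\bar y$. Hence for all $y,z\in\lf_0$
\[
\langle J_i\bar y,\bar z\rangle=\sqrt2\,\langle[x_i,y],z\rangle=\sqrt2\,\langle x_i,[y,z]\rangle=0.
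\]
It follows that $A$, $J_1A$, $J_2A$, $J_3A$ are pairwise orthogonal, so $\dim A\leq h-2$.

Let $(y_j)$ and $(a_k)$ be orthonormal bases of resp.\ $\lf_0$ and $A$. Then
\[
2\,\langle C_\lf x,x\rangle=2\sum_j|[x,y_j]|^2=\sum_j|\bar y_j|^2=\sum_{k}\sum_j\langle y_j,a_k\rangle^2\leq\sum_k|a_k|^2=\dim A.
\qedhere
\]
\end{proof}

\subsection{A numerical criterion}

\begin{proposition}\label{prop:criterion}
Suppose that
\begin{enumerate}
\item\label{crit:1} $C_\g$ acts on $\g$ and $\m$ by scalars $c_0$ and $c$ with $0<c<c_0+2$;
\item\label{crit:2} all eigenvalues of $C_{\g\oplus\g'}$ on $\m$ are greater than $(h-2)/2$.
\end{enumerate}
Then all elements of $\OO_{\min}\cap\g'^\perp$ are $\mathbf G$-unstable, and all elements of $\OO_{\min}\cap\g^\perp$ are $\mathbf G'$-unstable.
\end{proposition}
\begin{proof}
Suppose that some $\mathbf G$-orbit in $\OO_{\min}\cap\g'^\perp$ does not have $0$ in its closure.
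This closure is the same in the Zariski and in the Euclidean topology, and it is contained in $\OO_{\min}\cap\g'^\perp$.
Let $X$ be an element of minimal norm in it.

Write $X=x_2+\sqrt{-1}\,x_3$ with $x_2,x_3\in\uu$.
The compact group is transitive on the projectivization of $\OO_{\min}$, so it conjugates $X$ to a multiple of $e_\theta$.
After rescaling $X$, the vectors $x_2$ and $x_3$ are therefore part of an orthonormal basis $x_1,x_2,x_3$ of a long root subalgebra $\s$, and $x_1$ is proportional to $[x_2,x_3]$.

For $y\in\g\cap\uu$, the derivative at $t=0$ of $|\exp(\sqrt{-1}\,ty)X|^2$ is a non-zero multiple of $\langle y,[x_2,x_3]\rangle$, and it vanishes by minimality.
Together with $X\in\g'^\perp$, this gives
\begin{equation}\label{eq:three}
qx_1=0,\qquad q'x_2=q'x_3=0.
\end{equation}

Consider on $\s$ the quadratic form
\[
Q(x)=(c_0+2-c)\,|qx|^2-c\,|q'x|^2.
\]
The non-zero isotropic vectors of $\s\otimes\C$ belong to $\OO_{\min}$, so by Lemma~\ref{lemma:quadratic} the complexification of $Q$ vanishes on them.
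Hence $Q(x)=\nu|x|^2$ for some real number $\nu$.

By (\ref{eq:three}) and assumption (\ref{crit:1}), we have $\nu=Q(x_1)\leq0$ and $\nu=Q(x_2)\geq0$.
So $Q=0$, and (\ref{eq:three}) also yields $q'x_1=0$ and $qx_2=qx_3=0$.
In other words $\s\subseteq\m$.
Then Lemma~\ref{lemma:trace} applies to $\lf=\g\oplus\g'$, and contradicts assumption (\ref{crit:2}).

For the second assertion, the same argument gives (\ref{eq:three}) with $q$ and $q'$ exchanged.
Then $Q(x_1)\geq0\geq Q(x_2)$, and we conclude as before.
\end{proof}

\section{Theta lifts for exceptional pairs}\label{s:exc}

\subsection{The finiteness theorem}

\begin{theorem}\label{thm:main}
Let $\Pi$ be a minimal representation of $E$, and $(G,G')$ an exceptional pair in $E$ which is not of type $\ty D4\times\ty D4$ in $\ty E8$.
Then $(G,G')$ is contracting for $\Pi$, and all the conclusions of Theorem~\ref{thm:length} hold.
In particular, for every irreducible representation $\pi$ of $G$ or of $G'$, the big theta lift $\Theta(\pi)$ and all the higher lifts $\Theta_i(\pi)$ have finite length.
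\end{theorem}

\begin{table}[ht]
\caption{Exceptional pairs with $\g\neq\ty A1$}\label{table:pairs}
\begin{center}
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{cccccc}
$\g$ & $\e$ & $\g'$ & summand of $\m$ & $\kappa$ & $(h-2)/2$\\
\hline
$\ty A2$ & $\ty D4$ & $\ty T2$ & $3\otimes\chi$ & $4$ & $2$\\
$\ty A2$ & $\ty F4$ & $\ty A2^{(2)}$ & $3\otimes6$ & $6$ & $7/2$\\
$\ty A2$ & $\ty E6$ & $2\ty A2$ & $3\otimes3\otimes3$ & $8$ & $5$\\
$\ty A2$ & $\ty E7$ & $\ty A5$ & $3\otimes15$ & $12$ & $8$\\
$\ty A2$ & $\ty E8$ & $\ty E6$ & $3\otimes27$ & $20$ & $14$\\
$\ty G2$ & $\ty F4$ & $\ty A1^{(8)}$ & $7\otimes5$ & $11/2$ & $7/2$\\
$\ty G2$ & $\ty E6$ & $\ty A2^{(2)}$ & $7\otimes8$ & $7$ & $5$\\
$\ty G2$ & $\ty E7$ & $\ty C3$ & $7\otimes14$ & $10$ & $8$\\
$\ty G2$ & $\ty E8$ & $\ty F4$ & $7\otimes26$ & $16$ & $14$\\
$\ty D4$ & $\ty E6$ & $\ty T2$ & $8\otimes\chi$ & $8$ & $5$\\
$\ty D4$ & $\ty E7$ & $3\ty A1$ & $8\otimes2\otimes2\otimes1$ & $10$ & $8$\\
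$\ty D4$ & $\ty E8$ & $\ty D4$ & $8\otimes8$ & $14$ & $14$\\
$\ty F4$ & $\ty E7$ & $\ty A1^{(3)}$ & $26\otimes3$ & $40/3$ & $8$\\
$\ty E6$ & $\ty E7$ & $\ty T1$ & $27\otimes\chi$ & $18$ & $8$
\end{tabular}
\end{center}
\end{table}

\begin{proof}
Instability is not affected by extension of scalars. After embedding $F$ into $\C$, it is enough to check the two assumptions of Proposition~\ref{prop:criterion}.

On the simple module of highest weight $\lambda$, the Casimir operator of a simple subalgebra of Dynkin index $j$ acts by $(\lambda,\lambda+2\rho)/j$.
Here the form is that of the subalgebra, normalized so that its long roots have square length $2$.
As a $\g$-module, $\m$ is a sum of non-trivial simple modules of the smallest dimension, and we find the following values.
\[
\begin{array}{c|cccccc}
\g & \ty A1 & \ty A2 & \ty G2 & \ty D4 & \ty F4 & \ty E6\\
\hline
c_0 & 4 & 6 & 8 & 12 & 18 & 24\\
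c & 3/2 & 8/3 & 4 & 7 & 12 & 52/3
\end{array}
\]
So assumption (\ref{crit:1}) always holds.

If $\g=\ty A1$, then $\g\oplus\g'$ is a symmetric subalgebra of $\e$.
Its Casimir operator therefore acts on $\m$ as half of $C_\e=2h$, and assumption (\ref{crit:2}) holds.

In the other cases, Table~\ref{table:pairs} gives one simple summand of the $(\g\oplus\g')$-module $\m$, according to the standard branching rules.
The other summands are obtained from it by duality and by automorphisms of $\e$ preserving the pair, so $C_{\g\oplus\g'}$ acts on $\m$ by a single scalar $\kappa$.
In the table modules are denoted by their dimensions, $14$ being the summand of $\wedge^2\C^6$.
A superscript indicates a Dynkin index different from $1$.
The symbol $\ty Tn$ stands for a toral subalgebra of dimension $n$, and $\chi$ for a character of it; in these rows already $c>(h-2)/2$.

For instance, the four pairs of the table in $\ty E8$ and $\ty E7$ with $\g'=\ty E6$, $\ty F4$, $\ty D4$, $\ty C3$ have resp.
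\[
\kappa=\tfrac83+\tfrac{52}3,\qquad\kappa=4+12,\qquad\kappa=7+7,\qquad\kappa=4+6.
\]
The last two columns show that $\kappa>(h-2)/2$, except for $\ty D4\times\ty D4$ in $\ty E8$.
\end{proof}

Dual pairs are often taken with disconnected members, such as $\mathrm{PGL}_3\rtimes\mathbb Z/2$.
Finite length of the big theta lift holds for them as well.
Indeed, let $G_1\supseteq G$ and $G_1'\supseteq G'$ be commuting groups in which $G$ and $G'$ have finite index.
An irreducible representation $\pi$ of $G_1$ has finite length on $G$, and $(\Pi\otimes\pi^\vee)_{G_1}$ is a quotient of $\Theta(\pi|_G)$.

\subsection{The pair of type $\ty D4\times\ty D4$}
Let now $E$ be the group of $F$-points of the split group of type $\ty E8$, and $\Pi$ its minimal representation.
Let $J$ be the Jordan algebra of Hermitian $3\times3$ matrices over the split octonions, with determinant $\det$, adjoint $x\mapsto x^\#$ and cross product $\times$.
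Let $\Delta\subset J$ be the subspace of diagonal matrices.

Consider the Heisenberg parabolic subgroup $MN$ of $E$, and let $Z$ be the center of $N$.
The derived group $M_1$ of $M$ is simply connected of type $\ty E7$.
We identify both $N/Z$ and its dual with the Freudenthal module
\[
W=F\oplus J\oplus J\oplus F.
\]
Let $\mathcal C\subset W$ be the set of non-zero rational points of the cone of highest weight vectors.
Its elements with first coordinate $1$ are the vectors $(1,x,x^\#,\det x)$, for $x\in J$.

We need the following result of Magaard and Savin (\cite[\S6]{MS97}, see also \cite{GS05}).
The space of coinvariants $\Pi_Z$ contains $C_c^\infty(\mathcal C)$ as an $M_1N$-submodule, where $M_1$ acts by translations and $n\in N/Z$ acts as multiplication by the function $w\mapsto\psi(w(n))$.

Let $G\cong\mathrm{Spin}_8(F)$ be the group of automorphisms of $J$ fixing $\Delta$ pointwise, regarded as a subgroup of $M_1$.
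It acts on the off-diagonal entries $x_1,x_2,x_3$ of $x\in J$ through its three $8$-dimensional representations.
Let $G'$ be the group of $F$-points of its connected centralizer.
Then $(G,G')$ is the split exceptional pair of type $\ty D4\times\ty D4$.

\begin{theorem}\label{thm:D4}
There exists an irreducible subquotient $\pi$ of an unramified principal series of $G$ such that $\Theta(\pi)$ has infinite length.
\end{theorem}
\begin{proof}
\noindent{\em Step 1.}
We describe part of the Whittaker module of $\Pi$ with respect to $G'$.
The group $N'=N\cap G'$ is the unipotent radical of the Heisenberg parabolic subgroup of $G'$, and $N'/Z$ is $W^G=F\oplus\Delta\oplus\Delta\oplus F$.
For $u\in\Delta$, the transformation
\[
(\alpha,x,y,\beta)\mapsto\bigl(\alpha+(x,u)+(y,u^\#)+\beta\det u,\;x+y\times u+\beta u^\#,\;y+\beta u,\;\beta\bigr)
\]
of $W$ belongs to $M_1\cap G'$, where $(-,-)$ is now the trace form of $J$.
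These transformations form a group $A\cong F^3$, and $U'=AN'$ is a maximal unipotent subgroup of $G'$.

The vector $\xi=(1,0,0,0)$ is fixed by $A$.
Let $\eta$ be the character of $U'$ given by $\psi\circ\xi$ on $N'$ and by $\psi(u_1+u_2+u_3)$ on $A$. It is non-degenerate.

Let $Y$ be the set of elements of $\mathcal C$ whose projection to $W^G$ is $\xi$.
Twisted Jacquet functors are exact, and the space of $(N',\eta)$-coinvariants of $C_c^\infty(\mathcal C)$ is $C_c^\infty(Y)$.
So we have an inclusion of representations of $G$
\begin{equation}\label{eq:whittaker}
C_c^\infty(Y)_{A,\eta}\subseteq\Pi_{U',\eta}.
\end{equation}

The elements of $Y$ are the vectors $(1,x,x^\#,0)$ such that $x$ and $x^\#$ have zero diagonal and $\det x=0$.
Denoting by $\mathrm n$ the octonion norm, we can write
\[
Y=\{(x_1,x_2,x_3)\;|\;\mathrm n(x_1)=\mathrm n(x_2)=\mathrm n(x_3)=\tr(x_1x_2x_3)=0\}.
\]
The off-diagonal entries of $x^\#$ are $y_i=\overline{x_jx_k}$, where $(i,j,k)$ is a cyclic permutation of $(1,2,3)$.
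The element $u$ of $A$ fixes each $y_i$, and sends $x_i$ to $x_i-u_iy_i$.

\smallskip
\noindent{\em Step 2.}
Let $B=TU$ be a Borel subgroup of $G$. We exhibit an open subset of $Y$ on which $B\times A$ acts freely, by the device used in the local structure theorem (see \cite{Kn94}).

Let $\ell_1,\ell_2,\ell_3$ be non-zero $B$-semiinvariant linear forms on the three $8$-dimensional representations, and $\ell_0$ one on the exterior square of the first, which is the adjoint representation.
The functions
\[
f_0=\ell_0(x_1\wedge y_1),\qquad f_i=\ell_i(y_i)\quad(i=1,2,3)
\]
are $A$-invariant on $Y$. They are $B$-semiinvariant, and their weights are the four fundamental weights.
Their product $f$ has the regular weight $\rho$. Let $Y_f\subset Y$ be the open set where $f\neq0$.

For $x\in Y_f$, let $\phi(x)\in\g^*$ be the linear form $\zeta\mapsto(\zeta f)(x)/f(x)$.
It belongs to the affine space $S$ of linear forms which restrict to $\rho$ on the Lie algebra of $B$.
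Since $\rho$ is regular, $U$ acts simply transitively on $S$.
The map
\[
Y_f\to S\times(F^\times)^4\times F^3,\qquad
x\mapsto\Bigl(\phi(x),\,\bigl(f_i(x)\bigr)_{0\leq i\leq3},\,\bigl(\ell_i(x_i)/\ell_i(y_i)\bigr)_{1\leq i\leq3}\Bigr)
\]
is equivariant for $B\times A$, and this group acts simply transitively on the target.
Hence $Y_f\cong B\times A\times D$ equivariantly, where $D$ is a fiber.

We claim that $D$ is infinite.
In Zorn's model, the octonions contain two totally isotropic $3$-dimensional subspaces $V$ and $V^*$ with $V\cap V^*=0$, both made of elements of trace zero.
Up to sign, the multiplication on $V$ is the vector product $V\times V\to V^*$, and $\tr(vv'v'')$ is the determinant.
For independent $v,v'\in V$, the triple $(v,v',v+v')$ is therefore a point of $Y$ with $y_1,y_2,y_3\neq0$ and $x_1\wedge y_1\neq0$.
A suitable $G$-translate of it lies in $Y_f$, so $Y_f$ is not empty.

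At any point of $Y_f$ the four equations of $Y$ have independent differentials.
Indeed, all $x_i$ are non-zero, and the partial differentials of $\mathrm n(x_1)$ and $\tr(x_1x_2x_3)$ with respect to $x_1$ are the pairings with the independent vectors $x_1$ and $y_1$.
So $Y_f$ is an $F$-analytic manifold of dimension $20$.
As $B\times A$ has dimension $19$, the claim follows.

\smallskip
\noindent{\em Step 3.}
Let $T_0$ be the maximal compact subgroup of $T$, and $R=\C[T/T_0]$.
Consider the $R$-module $\mathcal M$ of $T_0$-fixed vectors in the Jacquet module $(\Pi_{U',\eta})_U$.
By (\ref{eq:whittaker}) and Step 2, this Jacquet module contains $C_c^\infty(T)\otimes C_c^\infty(D)$.
Hence $\mathcal M$ contains a free $R$-module of infinite rank.

Choose elements $v_1,v_2,\ldots$ of $\mathcal M$ which form a basis of $\mathcal M\otimes_R\mathrm{Frac}(R)$.
The space $\mathcal M$ has countable dimension over $\C$, as $\Pi$ does.
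So the coordinates of its elements in this basis have denominators in a countable multiplicative subset of $R\setminus\{0\}$.
Since $\C$ is uncountable, there exists an unramified character $\chi$ of $T$ at which none of these denominators vanishes.
Evaluating the coordinates at $\chi$, we obtain infinitely many independent elements of $\Hom_T(\mathcal M,\chi)$.

By Frobenius reciprocity, with unnormalized induction, $\Hom_G(\Pi_{U',\eta},\Ind_B^G\chi)$ is infinite dimensional.
The representation $\Ind_B^G\chi$ has finite length, so $\Hom_G(\Pi_{U',\eta},\pi)$ is infinite dimensional for one of its irreducible subquotients $\pi$.
This space is the linear dual of $\Theta(\pi)_{U',\eta}$.

By exactness and by the uniqueness of Whittaker models (\cite{Sh74}), the space of $(U',\eta)$-coinvariants of a representation of $G'$ of finite length is finite dimensional.
We conclude that $\Theta(\pi)$ has infinite length.
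\end{proof}

\end{document}
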